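\documentclass[psamsfonts]{amsart}

\usepackage{amssymb,amsfonts}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm1}{Theorem A}
\newtheorem*{thm2}{Theorem B}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}

\title[Mean convex exhaustion functions]{Mean convex exhaustion functions on open manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every open manifold with positive Ricci curvature carries a smooth strictly mean convex exhaustion function, although its Busemann function need not be proper. Under nonnegative Ricci curvature, such a function exists if and only if there is no cylindrical end. This is the analogue for Ricci curvature of the Greene--Wu theorem on convex exhaustion functions.
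\end{abstract}

\maketitle

The structure theory of open (complete, connected, noncompact, boundaryless) manifolds with nonnegative sectional curvature rests on the existence of a convex exhaustion function. Here an exhaustion function is a proper function that is bounded below. Cheeger--Gromoll built one from Busemann functions \cite{CGsoul}, and Greene--Wu showed that under positive curvature there is one that is smooth and strictly convex \cite{GW}. To describe the convexity that goes with Ricci curvature, for a smooth function $f$ on an $n$-manifold $M$ we put
$$\lambda(f)(x)=\min\{\tr_P\Hess f \mid P\subset T_xM \text{ is a hyperplane}\},$$
and we call $f$ \textit{strictly mean convex} where $\lambda(f)>0$. These are the strictly $(n-1)$-convex functions of Wu \cite{Wu87}. Their regular level sets have positive mean curvature, they are strictly subharmonic on minimal hypersurfaces, and their critical points have index at most $n-2$. Manifolds exhausted by such a function were studied by Gromov under the name \textit{Plateau--Stein} \cite{Gro}.

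When $\Ric>0$, the natural candidate is the spherical Busemann function
$$\hat b_p(x)=\lim_{t\to\infty}\big(t-d(x,\partial B_t(p))\big).$$
Shen showed that if $\hat b_p$ is proper, then it can be reparametrized and smoothed into a strictly mean convex exhaustion function \cite{Shen93}. Properness holds under Euclidean volume growth by Shen \cite{Shen96}, under linear growth by Sormani \cite{Sor98}, and under at most quadratic growth by recent work of Chen--Ma \cite{CM}. In general it fails. Pan--Wei found examples with $\Ric>0$ and non-proper $\hat b_p$ in all dimensions $n\ge4$ \cite{PW}, and there are now examples on $\mathbb R^n$ for all $n\ge 3$ \cite{R3,Xue}. These examples rule out the candidate, but they leave open whether the exhaustion function exists.

In this paper, we show that it always does. We also determine exactly when it exists under $\Ric\ge0$. A \textit{cylindrical end} of $M$ is a closed domain isometric to a Riemannian product $\Sigma\times[0,\infty)$, where $\Sigma$ is a closed $(n-1)$-manifold.

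\begin{thm1}
Let $M$ be an open manifold of dimension $n\ge2$ with $\Ric\ge0$. The following are equivalent.\\
(1) $M$ has no cylindrical end.\\
(2) $M$ has a smooth strictly mean convex exhaustion function.\\
(3) For every compact set $K$, there is a compact set that contains all compact minimal hypersurfaces whose (possibly empty) boundary lies in $K$.\\
In particular, (2) and (3) hold on every open manifold with $\Ric>0$.
\end{thm1}

By the splitting theorem \cite{CGsplit}, a cylindrical end forces linear volume growth, so Theorem A applies whenever the growth is not linear. Strict mean convexity is an open condition, so the function in (2) can be chosen to be Morse. Thus under (1), in every dimension including four, $M$ has a smooth handle decomposition with handles of index at most $n-2$. For $\Ric>0$ this removes the properness hypothesis from Shen's topological theorem \cite{Shen93}, and it contains the vanishing of $H_{n-1}(M;\mathbb Z)$ proved by Shen--Sormani \cite{SS}.

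Statement (3) is a convex hull property, with no assumption of stability or area bounds. It is not a formal consequence of an exhaustion by mean convex \textit{domains}, because a minimal hypersurface may cross their boundaries. See \cite{BZ,Das} for recent results on exhaustions by domains whose mean curvature has a sign. Our main tool for (3) is the following estimate.

\begin{thm2}
Let $M$ be an open $n$-manifold with $\Ric\ge0$. If a compact minimal hypersurface with boundary in $\overline{B_\rho}(p)$ contains a point at distance $L\ge10\rho$ from $p$, then
$$\inf_{T\ge L}\frac{\vol B_T(p)}{T^2}\le C(n)\,\frac{\vol B_\rho(p)}{\rho^2}.$$
\end{thm2}

For example, if $\vol B_R(p)\ge c\,(R/r)^{2+\epsilon}\vol B_r(p)$ for all $R\ge r>0$, then all these hypersurfaces lie in $B_{C\rho}(p)$, where $C=C(n,c,\epsilon)$. We prove both (3) and Theorem B for a class of compact sets that includes the supports of stationary varifolds (Definition \ref{def_min}).

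For Theorem A, a duality argument reduces (2) to the hull property for these sets (Theorem \ref{exhaustion}). If the hull property fails, then the maximum principle gives a point on every large sphere at which all Busemann functions are bounded by a fixed constant. This forces $r^{-2}\vol B_r(p)\to\infty$ (Proposition \ref{growth}), which contradicts Theorem B. In other words, the failure of properness supplies the volume growth that we need. For Theorem B, we enclose the hypersurface in a soap film and inflate the film. Comparing two nearby obstacle problems shows that a very small pressure already pushes the film far away, and this is only possible if the volume growth is slow.

The duality argument adapts ideas of Rossi \cite{Rossi} and Harvey--Lawson \cite{HL}. Proposition \ref{growth} is a consequence of \cite[Theorem 1.10]{CM}, and the short proof that we include uses the same test functions on thin bands. Nested minimizers of area minus a multiple of volume go back to Barozzi--Gonzalez--Tamanini \cite{BGT}, and soap bubbles with an inner obstacle are also used in \cite{BZ}.

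\section{Minimal sets and the exhaustion function}

\subsection{Distance functions from minimal sets}\label{subsec_dist}

Throughout, $M$ is an open $n$-manifold with $\Ric\ge0$ and base point $p$. We write $|E|$ for the volume of a set $E$, $d_E$ for the distance from $E$, and $v(r)=|B_r(p)|$.

An inequality $\Delta u\le q$ on an open set $O$, with $u$ Lipschitz and $q$ bounded, is meant in the sense of distributions. It can be tested against any compactly supported Lipschitz function $\psi\ge0$ with $\{\psi>0\}\subset O$. For a constant $h$, the inequality $\Delta u\le h$ holds on $O$ provided that $\Delta\phi(y)\le h$ whenever a smooth function $\phi$ touches $u$ from below at a point $y\in O$ \cite{Ishii}.

A \textit{horofunction} is a locally uniform limit
$$b=\lim_{i\to\infty}\big(d(p,x_i)-d_{x_i}\big),\qquad d(p,x_i)\to\infty.$$
It is $1$-Lipschitz with $b(p)=0$, and $\Delta b\ge0$ by Laplacian comparison. From every point there is a ray along which $b$ increases at unit speed, so $|\nabla b|=1$ almost everywhere.

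The following notion is a form of White's $(n-1,0)$ sets \cite{White}.

\begin{defn}\label{def_min}
Let $K\subset M$ be compact, possibly empty. A compact set $A$ is \textit{minimal outside $K$} if $\lambda(f)(a)\le0$ whenever $a\in A\setminus K$, the function $f$ is smooth near $a$, and $f|_A$ has a local maximum at $a$.
\end{defn}

Compact minimal hypersurfaces with boundary in $K$ are minimal outside $K$. If $A$ is minimal outside $K$, then so is $A\cup K$. Suppose instead that the condition fails for some $a$ and $f$. After subtracting $f(a)+d_a^4$ from $f$, we find $\delta>0$ and a small closed ball $B$ centered at $a$ such that
\begin{equation}\label{fail}
B\cap K=\emptyset,\quad \lambda(f)>0\text{ on }B,\quad f(a)=0,\quad f<-2\delta\text{ on }A\cap\partial B.
\end{equation}
We will often use that $\lambda(f_1+f_2)\ge\lambda(f_1)+\lambda(f_2)$, and that $\lambda(\theta\circ f)\ge\theta'(f)\lambda(f)$ when $\theta$ is convex and nondecreasing.

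\begin{lem}\label{varifold}
Let $\mu$ be a compactly supported positive Radon measure on the bundle of tangent hyperplanes, such that $\int\tr_P\Hess F\,d\mu(P)=0$ for all $F\in C_c^\infty(M\setminus K)$. Then the projection $A\subset M$ of the support of $\mu$ is minimal outside $K$.
\end{lem}

\begin{proof}
Otherwise we have \eqref{fail}. Let $\theta$ be smooth and convex, with $\theta=0$ on $(-\infty,-\delta]$ and $\theta'>0$ on $(-\delta,\infty)$. Let $\chi$ be a cutoff function supported in the interior of $B$ and equal to $1$ near $A\cap B\cap\{f\ge-\delta\}$. Then $F=\chi\cdot\theta(f)$ has $\lambda(F)\ge0$ on $A$ and $\lambda(F)>0$ near $a$. Thus the integral is positive, a contradiction.
\end{proof}

We say that a closed set $D$ has $H\le h$ at $a\in D$ if
$$\tr_{\nabla f(a)^\perp}\Hess f\le h$$
for every smooth $f$ near $a$ such that $|\nabla f(a)|=1$ and $f|_D$ has a local maximum at $a$. A set $A$ that is minimal outside $K$ has $H\le0$ on $A\setminus K$. Indeed, if the above trace is positive, then $\lambda(e^{mf})(a)>0$ for large $m$.

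\begin{lem}\label{laplace}
Let $D$ be closed, let $y\notin D$, and let $a$ be a nearest point of $D$ to $y$. If $D$ has $H\le h$ at $a$ and a smooth function $\phi$ touches $d_D$ from below at $y$, then $\Delta\phi(y)\le h$.
\end{lem}

\begin{proof}
Let $\sigma:[0,\ell]\to M$ be a unit speed minimal geodesic from $a$ to $y$. We have $|\nabla\phi(y)|\le1$ and $\phi(\sigma(t))\le t$ near $t=\ell$, with equality at $\ell$. Therefore
$$\nabla\phi(y)=\sigma'(\ell),\qquad \Hess\phi(\sigma'(\ell),\sigma'(\ell))\le0.$$
For small $w\in T_aM$, let $w(t)$ be its parallel transport along $\sigma$, and let $\mathcal L(w)$ be the length of the curve $t\mapsto\exp_{\sigma(t)}w(t)$. Define a smooth function near $a$ by
$$f(\exp_aw)=\phi(\exp_yw(\ell))-\mathcal L(w).$$
Then $f(a)=0$, and $f\le0$ on $D$ because $\phi\le d_D$. The first variation formula gives $d\mathcal L(0)=0$, so $\nabla f(a)=\sigma'(0)$. The second variation formula gives
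$$h\ge\tr_{\sigma'(0)^\perp}\Hess f=\tr_{\sigma'(\ell)^\perp}\Hess\phi+\int_0^\ell\Ric(\sigma',\sigma')\,dt\ge\Delta\phi(y).\qedhere$$
\end{proof}

The next lemma uses the splitting argument of Cheeger--Gromoll \cite{CGsplit} and Kasue \cite{Kasue}.

\begin{lem}\label{max}
Suppose that $M$ has no cylindrical end, and let $A\ne\emptyset$ be minimal outside $K$. Then $K\ne\emptyset$, and $\max_Ab\le\max_Kb$ for every horofunction $b$.
\end{lem}

\begin{proof}
Let $b$ be a horofunction and let $m=\max_Ab$. Suppose that $\epsilon=m-\max_Kb$ is positive, where $\epsilon=\infty$ if $K=\emptyset$. The function $w=d_A-b+m$ is nonnegative. Take a ray that starts at a maximum point of $b|_A$ and along which $b$ increases at unit speed. Then $w=0$ on this ray, and the ray leaves $A$ immediately.

If a point $y$ has a nearest point in $A$ that lies in $K$, then $w(y)\ge\epsilon$. Hence by Lemma \ref{laplace}, both $d_A$ and $w$ are superharmonic on $\{w<\epsilon\}\setminus A$. By the strong minimum principle, $w=0$ on the component $U$ of $M\setminus A$ that the ray enters. On $U$, the function $b=d_A+m$ is then harmonic with $|\nabla b|=1$, and the Bochner formula gives $\Hess b=0$. The sets $U\cap\{1\le d_A\le t\}$ are compact. Thus the flow of $\nabla b$ identifies $U\cap\{d_A\ge1\}$ isometrically with $\Sigma\times[0,\infty)$, where $\Sigma=U\cap\{d_A=1\}$. This is a cylindrical end, a contradiction.
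\end{proof}

\subsection{From hulls to exhaustion functions}\label{subsec_hull}

This subsection does not use the curvature assumption.

\begin{lem}\label{separate}
Suppose that no nonempty compact set is minimal outside $\emptyset$. Let $\emptyset\ne K\subset N$ be compact. Then there is a set $\hat K$, minimal outside $K$, such that for every compact $Z\subset N\setminus\hat K$ there are positive functions $u_m\in C^\infty(M)$ with the following properties:\\
(1) $u_m$ is strictly mean convex on $N$;\\
(2) $u_m\to0$ uniformly on $K$, together with derivatives of every order;\\
(3) $u_m\to\infty$ and $\lambda(u_m)\to\infty$ uniformly on $Z$.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the set of smooth functions on $M$ that are strictly mean convex on $N$. Suppose that $\mathcal C$ is empty. Then the functions $P\mapsto\tr_P\Hess f$ form a linear space of continuous functions on the compact bundle of hyperplanes over $N$, and this space contains no positive function. By the Hahn--Banach theorem it is annihilated by a nonzero positive measure. Lemma \ref{varifold} now contradicts our assumption. Hence $\mathcal C\ne\emptyset$.

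We define the hull
$$\hat K=\{x\in N\mid f(x)\le\max\nolimits_Kf\text{ for all }f\in\mathcal C\}.$$
It is compact and contains $K$. Given $Z$, by compactness there are $f_1,\dots,f_l\in\mathcal C$, $l\ge1$, that are negative on $K$, hence on $\hat K$, and satisfy $\max_if_i>0$ on $Z$. The functions $u_m=\sum_ie^{mf_i}$ satisfy (1)--(3).

It remains to prove that $\hat K$ is minimal outside $K$. If not, we have \eqref{fail} with $A=\hat K$. Apply the above construction to $Z=N\cap\partial B\cap\{f\ge-2\delta\}$. For large $m$, the function $u=u_m-\delta$ is negative on $K$ and satisfies $u>f$ on $N\cap\partial B$. On $B$, we replace $u$ by a regularized maximum $\Theta(u,f)$. Here $\Theta(s,t)\ge\max\{s,t\}$ is smooth, convex and nondecreasing in each variable, with $\Theta_s+\Theta_t=1$, and it equals $\max\{s,t\}$ unless $|s-t|$ is very small. The resulting function is smooth near $N$ and strictly mean convex on $N$, so a cutoff makes it an element of $\mathcal C$. It is negative on $K$ and nonnegative at $a$, which contradicts $a\in\hat K$.
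\end{proof}

\begin{thm}\label{exhaustion}
Suppose that no nonempty compact set is minimal outside $\emptyset$, and that for each $\rho>0$ the sets that are minimal outside $\overline{B_\rho}(p)$ lie in a common ball. Then $M$ has a smooth strictly mean convex exhaustion function.
\end{thm}

\begin{proof}
Choose radii $0<r_1<r_2<\cdots$ tending to infinity such that every set that is minimal outside $K_j=\overline{B_{r_j}}(p)$ lies in $B_{r_{j+1}}(p)$. Let $Z_j=K_{j+2}\setminus B_{r_{j+1}}(p)$. We apply Lemma \ref{separate} to $(K,N,Z)=(K_j,K_{j+2},Z_j)$ for $j=1,2,\dots$ in turn. This gives positive functions $f_j\in C^\infty(M)$, strictly mean convex on $K_{j+2}$, with $\|f_j\|_{C^j(K_j)}\le2^{-j}$ and
$$f_j\ge j,\qquad \lambda(f_1+\cdots+f_j)>0\qquad\text{on }Z_j.$$
The sum $f=\sum_jf_j$ is smooth, positive and proper. On $K_2$ every term is strictly mean convex. On $Z_j$ the sum of the first $j$ terms is strictly mean convex, and so is each later term. These sets cover $M$, so $\lambda(f)>0$ everywhere.
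\end{proof}

\subsection{Boundedness of minimal sets}\label{subsec_bounded}

We first show that the volume growth is superquadratic at the scales where properness fails. As mentioned above, this also follows from \cite[Theorem 1.10]{CM}.

\begin{prop}\label{growth}
Let $R_i=d(p,x_i)\to\infty$. If $\sup_ib(x_i)<\infty$ for every horofunction $b$, then $v(R_i)/R_i^2\to\infty$.
\end{prop}

\begin{proof}
Otherwise, after passing to a subsequence, $v(R_i)/R_i^2$ is bounded and $\beta_i=R_i-d_{x_i}$ converges to a horofunction $b$. Let
$$\delta_i=i^{-1}+\sup\nolimits_{B_1(p)}|b-\beta_i|\to0.$$
We fix a large $i$ and drop it from the notation. The functions $F=b+\beta$ and $G=b-\beta$ satisfy
$$\langle\nabla F,\nabla G\rangle=0,\qquad|\nabla F|^2+|\nabla G|^2=4$$
almost everywhere. On the band $S=\{|G|<2\delta,\ F>-2\}$ we have
$$-1-\delta<\beta=R-d_x<b+2\delta\le b(x)+d_x+2\delta.$$
Since $b(x_i)$ is bounded above, it follows that $R/4<d_x<2R$ and $F<2R$ on $S$. In particular, $\Delta F\ge-4\kappa$ on $S$, where $\kappa=(n-1)/R$. We test this inequality against $\eta(G)\zeta(F)$, where
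$$\eta(t)=\min\{1,(2-|t|/\delta)_+\},\qquad\zeta(t)=e^{\kappa t}\min\{4,(t+2)_+\}.$$
By orthogonality the derivative of $\eta$ does not contribute, and we obtain
$$\int\eta(G)\zeta'(F)|\nabla F|^2\le\kappa\int\eta(G)\zeta(F)\big(|\nabla F|^2+|\nabla G|^2\big).$$
The function $\zeta'-\kappa\zeta$ equals $e^{\kappa t}$ for $|t|<2$ and vanishes for $|t|>2$. On $B_1(p)$ we have $|F|<2$ and $\eta(G)=1$. Therefore
\begin{equation}\label{band}
\int_{B_1(p)}|\nabla F|^2\le\frac{C(n)}{R}\int_S|\nabla G|^2.
\end{equation}

To estimate the right side, let $0\le\chi\le1$ be a function of $d_x$ with $|\nabla\chi|\le8/R$, equal to $1$ where $R/4\le d_x\le2R$, and vanishing unless $R/8<d_x<3R$. Let $\tau$ be the truncation of $G$ to the interval $[-2\delta,2\delta]$. We test $\Delta b\ge0$ against $\chi(2\delta+\tau)$, test $\Delta\beta\ge-8\kappa$ against $\chi(2\delta-\tau)$, and add. This gives
$$\int_S|\nabla G|^2\le\int\chi\langle\nabla\tau,\nabla b-\nabla\beta\rangle\le8\delta\int|\nabla\chi|+32\delta\kappa\int\chi\le C(n)\,\delta\,\frac{v(4R)}{R}.$$
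By \eqref{band} and Bishop--Gromov,
$$\int_{B_1(p)}|\nabla F_i|^2\le C(n)\,\delta_i\,\frac{v(R_i)}{R_i^2}\to0.$$
Since $F_i\to2b$ uniformly on $B_1(p)$, the function $b$ is constant there. This contradicts $|\nabla b|=1$.
\end{proof}

The next theorem is the general form of Theorem B. Its proof, in Section \ref{subsec_volume}, uses only Section \ref{subsec_dist}.

\begin{thm}\label{volume}
Let $A$ be minimal outside $\overline{B_\rho}(p)$, and suppose that $L=\max_Ad_p\ge10\rho$. Then
$$\inf_{T\ge L}\frac{v(T)}{T^2}\le C(n)\frac{v(\rho)}{\rho^2}.$$
\end{thm}

\begin{thm}\label{bounded}
Suppose that $M$ has no cylindrical end. Then for each $\rho>0$, the sets that are minimal outside $\overline{B_\rho}(p)$ lie in a common ball.
\end{thm}

\begin{proof}
Suppose that there are such sets $A_i$ with $L_i=\max_{A_i}d_p\to\infty$. If $\rho<r<L_i$, then $A_i$ meets the sphere $\{d_p=r\}$. Otherwise the nonempty compact set $A_i\setminus B_r(p)$ would be minimal outside $\emptyset$, contrary to Lemma \ref{max}. By the same lemma, for every $r>\rho$ we thus have a point $x_r$ with $d(p,x_r)=r$ and $b(x_r)\le\rho$ for all horofunctions $b$. Proposition \ref{growth} applies to every sequence of radii tending to infinity, so $v(r)/r^2\to\infty$. Hence $\inf_{T\ge L_i}v(T)/T^2\to\infty$, which contradicts Theorem \ref{volume}.
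\end{proof}

\begin{proof}[Proof of Theorem A]
Lemma \ref{max} and Theorems \ref{bounded} and \ref{exhaustion} show that (1) implies (2). If $f$ is as in (2) and $A$ is minimal outside a nonempty $K$, then $f|_A$ attains its maximum in $K$. So $A$ lies in the compact set $\{f\le\max_Kf\}$, and (3) holds. Finally, the cross-sections of a cylindrical end are closed minimal hypersurfaces that leave every compact set, so (3) implies (1).
\end{proof}

\subsection{The volume estimate}\label{subsec_volume}

We now prove Theorem \ref{volume}, and hence Theorem B. After rescaling, we assume that $\rho=1$ and $L\ge10$. We may also assume that $A$ contains $K=\overline{B_1}(p)$.

We write $\Per(E)$ for the perimeter of $E$ and $\Per(E;\cdot)$ for its perimeter measure; see \cite{Maggi} for background. Recall that
\begin{equation}\label{submodular}
\Per(E\cap E')+\Per(E\cup E')\le\Per(E)+\Per(E').
\end{equation}
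Every bounded set $E$ of finite perimeter satisfies
\begin{equation}\label{flux}
|E\cap B_s(x)|\le2s\Per(E)\qquad\text{for all }x\in M,\ s>0.
\end{equation}
To see this, take a horofunction $b$ and test $\Delta b\ge0$ against $\theta\cdot\min\{2s,(b-b(x)+s)_+\}$, where $0\le\theta\in C_c^\infty(M)$. This gives $\int_{B_s(x)}\theta\le2s\int|\nabla\theta|$, and we let $\theta$ approximate the characteristic function of $E$.

We use two obstacles,
$$\Omega_0=\{d_A<1\},\qquad\Omega_1=\{d_A<2\}.$$
Let $\Omega$ be one of them, let $W\supset\Omega$ be a compact smooth domain, and let $h\ge0$. By compactness and lower semicontinuity, the functional
$$J_h(D)=\Per(D)-h|D|$$
attains its minimum among the sets with $\Omega\subset D\subset W$. We call such a set a \textit{minimizer for $(\Omega,W,h)$}.

\begin{lem}\label{regular}
After a change on a null set, a minimizer $D$ is compact, satisfies $\overline\Omega\subset D\subset W$, and has the following properties:\\
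(1) $|D\cap B_r(x)|>0$ for all $x\in D$ and $r>0$;\\
(2) the restriction of $\epsilon^{-1}\vol$ to $\{0<d_D<\epsilon\}$ converges weakly to $\Per(D;\cdot)$ as $\epsilon\to0$;\\
(3) $D$ has $H\le h$ at every point of $D\setminus\overline\Omega$.
\end{lem}

\begin{proof}
Let $Y$ be a compact smooth domain. Extend its outer unit normal to a compactly supported vector field $X$ with $|X|\le1$ and $|\dv X|\le C$. The divergence theorem gives $\Per(Y)\le\Per(E')+C|Y\triangle E'|$ for every bounded $E'$. Taking $E'=E\cap Y$ and $E'=E\cup Y$ and using \eqref{submodular}, we get
$$\Per(E\cup Y)\le\Per(E)+C|Y\setminus E|,\qquad\Per(E\cap Y)\le\Per(E)+C|E\setminus Y|.$$
The obstacle $\Omega$ is a countable union of balls of one small radius, and one constant $C$ works for all these balls and for $W$. We add the balls to $E$ one at a time, pass to the limit, and intersect with $W$. It follows that
$$\Per((E\cup\Omega)\cap W)\le\Per(E)+C|E\triangle D|.$$
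Since $(E\cup\Omega)\cap W$ is a competitor for $D$, we conclude that
$$\Per(D)\le\Per(E)+(C+h)|E\triangle D|$$
for every bounded set $E$ of finite perimeter.

We can therefore apply the regularity theory of almost minimizers in local charts (\cite{Tam}; see also \cite[Chapters 21 and 26]{Maggi}). It gives the following. Up to a null set, $D$ equals the support of the restriction of $\vol$ to $D$, and we take this representative. There is $c>0$ such that $\Per(D;B_r(x))\ge cr^{n-1}$ for all $x\in\partial D$ and all small $r$. Finally, $D$ is a $C^1$ domain away from a closed set $Z\subset\partial D$ with $\mathcal H^{n-1}(Z)=0$.

Property (1) is now clear, and the convergence in (2) holds locally away from $Z$. For small $\epsilon<\eta$, the density bound and a packing argument show that the $\epsilon$-neighborhood of $\partial D\cap\{d_Z\le\eta\}$ has volume at most $C'\epsilon\Per(D;\{d_Z<2\eta\})$. The last perimeter tends to $0$ with $\eta$, which proves (2).

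Suppose that (3) fails at $a$, with a test function $f$ such that $f(a)=0$. After subtracting $d_a^4$, we may assume that the maximum is strict. The field $X=\nabla f/|\nabla f|$ has $\dv X>h$ on a small ball $B$ around $a$ that is disjoint from $\overline\Omega$. For small $\epsilon>0$, the set $E=D\cap B\cap\{f>-\epsilon\}$ is relatively compact in $B$, and $|E|>0$ by (1). For almost every such $\epsilon$,
\begin{align*}
h|E|<\int_E\dv X&\le\Per(D;B\cap\{f>-\epsilon\})-\mathcal H^{n-1}(D\cap B\cap\{f=-\epsilon\})\\
&=\Per(D)-\Per(D\setminus E).
\end{align*}
Thus $J_h(D\setminus E)<J_h(D)$, a contradiction.
\end{proof}

From now on we use these representatives. Let $D$ be a minimizer, let $u$ be $1$-Lipschitz, and let $\psi\ge0$ be Lipschitz with compact support. If $\Delta u\le q$ on $\{\psi>0\}\setminus D$ with $q$ bounded, then
\begin{equation}\label{parts}
-\int_{M\setminus D}\langle\nabla u,\nabla\psi\rangle\le\int\psi\,d\Per(D;\cdot)+\int_{M\setminus D}q\psi.
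\end{equation}
This follows by testing against $\psi\min\{1,d_D/\epsilon\}$ and using Lemma \ref{regular}(2).

The minimality of $A$ enters only through the next lemma.

\begin{lem}\label{source}
Let $D$ be a minimizer for $(\Omega_0,W,0)$. Then $\Delta d_D\le n-1$ on $M\setminus D$, and $\Delta d_D\le0$ on $\{d_p>d_D+2\}\setminus D$.
\end{lem}

\begin{proof}
On $M\setminus D$ we have $d_D\le d_A-1\le d_p-2$. Let $\phi$ touch $d_D$ from below at $y\notin D$. If some nearest point of $D$ to $y$ lies outside $\overline{\Omega_0}$, then $\Delta\phi(y)\le0$ by Lemmas \ref{laplace} and \ref{regular}(3). Otherwise $d_A(y)=d_D(y)+1$, so $\phi+1$ touches $d_A$ from below at $y$. If some nearest point of $A$ to $y$ lies outside $K$, then again $\Delta\phi(y)\le0$ by Lemma \ref{laplace}. In the remaining case $d_p(y)=d_D(y)+2$, and $\phi+2$ touches $d_p$ from below at $y$. Then $\Delta\phi(y)\le(n-1)/d_p(y)\le n-1$.
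\end{proof}

Next we show that a minimizer that reaches far must have large perimeter. Put
$$\alpha(r)=v(r)/r,\qquad c_0=40^{-n}.$$

\begin{lem}\label{density}
Let $D$ be a minimizer for $(\Omega,W,h)$ that contains a point $x$ with $d(p,x)=r$. Then $\Per(D)\ge c_0\alpha(r)$ in each of the following cases:\\
(1) $r\ge4L$ and $h\le1/r$;\\
(2) $r=L$, $h=0$ and $\Omega=\Omega_0$.
\end{lem}

\begin{proof}
Let $s=r/10$, $\psi=(2s-2d_D-d_x)_+$ and $U=\{\psi>0\}\setminus D$. On $U$ we have $d_D<s$ and $d_p>8s$. We claim that $\Delta d_D\le h$ on $U$. In case (1), the nearest points of $D$ to points of $U$ have $d_p>7s>L+2$. They therefore lie outside $\overline\Omega$, and Lemmas \ref{laplace} and \ref{regular}(3) apply. In case (2) we have $s\ge1$, and Lemma \ref{source} applies.

Since $-\langle\nabla d_D,\nabla\psi\rangle\ge1$ almost everywhere on $U$, inequality \eqref{parts} gives
$$|U|\le2s\Per(D)+2sh|U|.$$
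As $2sh\le1/5$, we get $|U|\le3s\Per(D)$. The set $U$ contains $B_{s/2}(x)\setminus D$, while $|B_{s/2}(x)\cap D|\le s\Per(D)$ by \eqref{flux}. By Bishop--Gromov,
$$r\Per(D)\ge|B_{r/20}(x)|\ge40^{-n}|B_{2r}(x)|\ge c_0v(r).\qedhere$$
\end{proof}

The following comparison says that if the obstacle grows by one unit and the pressure increases, then the whole film moves out by at least one unit.

\begin{lem}\label{compare}
Let $D_j$ be a minimizer for $(\Omega_j,W_j,h_j)$, $j=0,1$. Suppose that $h_0<h_1$ and $\{d_{W_0}<1\}\subset W_1$. Then $\{d_{D_0}<1\}\subset D_1$.
\end{lem}

\begin{proof}
The set $D_0\cap D_1$ is a competitor for $D_0$, and $D_0\cup D_1$ is a competitor for $D_1$. Adding the two resulting inequalities and using \eqref{submodular}, we get $(h_1-h_0)|D_0\setminus D_1|\le0$. Hence $D_0\subset D_1$ by Lemma \ref{regular}(1).

Let $u=d_{D_0}$ and $U_t=\{u<t\}\setminus D_1$. If a nearest point of $D_0$ to some $y\in U_1$ were in $\overline{\Omega_0}$, then $y$ would lie in $\Omega_1\subset D_1$. Therefore $\Delta u\le h_0$ on $U_1$, by Lemmas \ref{laplace} and \ref{regular}(3). We apply \eqref{parts} with $D=D_1$ and $\psi=(1-u)_+$ to obtain
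$$|U_1|\le\int_0^1\big(\Per(D_1;\{u<t\})+h_0|U_t|\big)\,dt.$$
On the other hand, $D_1\cup\{u<t\}$ is a competitor for $D_1$. For almost every $t\in(0,1)$, this gives
$$\Per(D_1;\{u<t\})+h_1|U_t|\le\mathcal H^{n-1}(\{u=t\}\setminus D_1).$$
By the coarea formula, the right side integrates to $|U_1|$. Thus $(h_1-h_0)\int_0^1|U_t|\,dt\le0$, and the open set $U_1$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
Let
$$I=\inf\{\Per(E)\mid E\text{ is bounded and contains }\Omega_0\},\qquad Q=(n-1)v(4).$$
Since $Q\le(n-1)4^nv(1)$, it suffices to show that $\inf_{T\ge L}v(T)/T^2\le C(n)Q$.

The number $I$ is the infimum of the perimeters of the minimizers for $(\Omega_0,W,0)$ as $W$ varies. All of them contain $A$, so $I\ge c_0\alpha(L)$ by Lemma \ref{density}(2). If $I\le Q$, then $v(L)/L^2\le Q/c_0$ and we are done. If $\alpha$ is bounded, then the infimum is $0$. So we assume that $I>Q$ and that $\alpha$ is unbounded.

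Put $\Lambda=4^n/c_0$. By Bishop--Gromov, $\alpha(4L)\le4^{n-1}\alpha(L)<\Lambda I$. Hence there is $T\ge4L$ with
$$\alpha(T)=\Lambda I.$$
Since $c_0\alpha(T)\ge16I$, Lemma \ref{density}(1) shows that
\begin{equation}\label{miss}
\text{a minimizer $D$ with $h\le1/T$ and $\Per(D)\le4I$ misses $\{d_p=T\}$.}
\end{equation}
In that case the perimeters of $D\cap B_T(p)$ and $D\setminus B_T(p)$ add up to $\Per(D)$.

We choose compact smooth domains with
$$\overline{B_T}(p)\subset W_0\subset B_{T+1}(p),\qquad\overline{B_{T+3}}(p)\subset W_1\subset B_{2T}(p).$$
Let $\mathcal E_j(h)$ be the minimum of $J_h$ for $(\Omega_j,W_j,h)$, and set
$$\Phi(h)=\mathcal E_1(h)-\mathcal E_0(h),\qquad h_*=\frac{1}{2^n\Lambda T}.$$
We will prove that $\Phi(0)\le Q$, that $\Phi(h_*)\ge0$, and that $\Phi'\le-I$.

\textit{Step 1: $\Phi(0)\le Q$.} Let $D$ be a minimizer for $(\Omega_0,W_0,0)$ and let $u=d_D$. By Lemma \ref{source}, we have $\Delta u\le q$ on $\{0<u<2\}$, where $q=n-1$ on $\overline{B_4}(p)$ and $q=0$ elsewhere. The coarea formula and \eqref{parts} with $\psi=\min\{1,(2-u)_+\}$ give
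$$\int_1^2\Per(\{u<t\})\,dt=|\{1<u<2\}|\le\Per(D)+Q.$$
For $1<t<2$ we have $\Omega_1\subset\{u<t\}\subset W_1$. Therefore $\mathcal E_1(0)\le\mathcal E_0(0)+Q$.

\textit{Step 2: $\Phi(h_*)\ge0$.} For a large domain $W$, a minimizer for $(\Omega_0,W,0)$ has perimeter at most $2I$. By \eqref{miss}, so does its intersection with $B_T(p)$. Thus $\mathcal E_0(0)\le2I$, and $\mathcal E_1(0)\le3I$ by Step 1. Now let $D$ be a minimizer for $(\Omega_1,W_1,h_*)$. Then
$$\Per(D)=\mathcal E_1(h_*)+h_*|D|\le\mathcal E_1(0)+h_*2^nv(T)\le4I.$$
By \eqref{miss}, $J_{h_*}(D)=J_{h_*}(D')+J_{h_*}(D'')$, where $D'=D\cap B_T(p)$ and $D''=D\setminus B_T(p)$. Since $D''\subset B_{2T}(p)$ and $4Th_*\le1$, inequality \eqref{flux} gives $J_{h_*}(D'')\ge0$. Since $\Omega_0\subset D'\subset W_0$, we conclude that $\mathcal E_1(h_*)\ge J_{h_*}(D')\ge\mathcal E_0(h_*)$.

\textit{Step 3: $\Phi'\le-I$ almost everywhere.} Choose a minimizer $D_j(h)$ for each $(\Omega_j,W_j,h)$. As an infimum of affine functions with bounded slopes, $\mathcal E_j$ is concave and Lipschitz, and $-|D_j(h)|$ is a supergradient at $h$. For $0\le h'<h$, Lemma \ref{compare}, the coarea formula and the definition of $I$ give
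$$|D_1(h)|-|D_0(h')|\ge\int_0^1\Per(\{d_{D_0(h')}<t\})\,dt\ge I.$$
Suppose that $\mathcal E_0$ and $\mathcal E_1$ are differentiable at $h$. Then $|D_1(h)|=-\mathcal E_1'(h)$, and $|D_0(h')|\to-\mathcal E_0'(h)$ as $h'\to h$. Hence $\Phi'(h)\le-I$.

The three steps give $0\le\Phi(h_*)\le Q-h_*I$. Consequently,
$$\frac{v(T)}{T^2}=\frac{\Lambda I}{T}=2^n\Lambda^2h_*I\le2^n\Lambda^2Q.\qedhere$$
\end{proof}

Shen's theorem \cite{Shen93} also covers positive $k$-th intermediate Ricci curvature, where properness yields a strictly $k$-convex exhaustion function. Properness is automatic for $k=1$, and by Theorem A it is unnecessary for $k=n-1$. We do not know whether it can be dropped for $2\le k\le n-2$, since the obstacle problems of Section \ref{subsec_volume} are specific to codimension one.

\end{document}
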